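\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator*{\Res}{Res}

\title[Analytic torsion of cones over pseudomanifolds]{The analytic torsion of the cone over an odd dimensional pseudomanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a compact oriented odd dimensional pseudomanifold, of any depth, whose strata have even codimension. We extend to the cone over $W$ the torsion formula that Hartmann and Spreafico obtained for a smooth section, and we give its boundary term in closed form. We then prove the Cheeger--M\"uller theorem for $W$: its analytic torsion equals its intersection R-torsion. The coefficients lie in any flat orthogonal bundle on the regular part. No acyclicity, spectral gap or isospectrality condition is imposed on the links.
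\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

The theorem of Cheeger \cite{Che1} and M\"uller \cite{Mul}, conjectured by Ray and Singer \cite{RS}, identifies the analytic torsion of a closed manifold with its Reidemeister torsion. After the work of Cheeger on the $L^2$ theory of singular spaces \cite{Che2,Che3}, Dar \cite{Dar} raised the same question for pseudomanifolds, with intersection homology in place of homology. A basic result in this direction is due to Hartmann and Spreafico \cite{HS1} (see also Vertman \cite{Ver1,Ver2}). For the cone of length $l$ over a closed connected oriented manifold $(W,g)$ of dimension $2p-1$, they proved
\begin{equation}\label{HS}
\log T_{\rm abs}(C_lW)=\frac12\sum_{q=0}^{p-1}(-1)^{q+1}\dim H^q(W)\log\frac{2(p-q)}{l}+\frac12\log T(W,l^2g)+A_{\rm BM,abs}(\partial C_lW),
\end{equation}
where the last term is the boundary anomaly of Br\"uning and Ma \cite{BM}.

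Isolated singularities are now well understood. Smooth sections of even dimension are treated in \cite{MuV,HS2}. Cheeger--M\"uller theorems for isolated conical singularities were obtained by Ludwig \cite{Lud1} and by Hartmann and Spreafico \cite{HS3}, and for horns by Spreafico \cite{Spr2}.

Less is known for non isolated singularities. Consider an odd dimensional space with one singular stratum, of odd dimension. Mazzeo and Vertman \cite{MaV} proved that the Ray--Singer metric is independent of the choice of an even edge metric, assuming that the indicial roots are constant along the stratum. It has been identified with a combinatorial invariant in two cases. In the first, the singularity is put along a submanifold of a smooth manifold, so that the links are spheres \cite{MaV,HV}. In the second, due to Albin, Rochon and Sher \cite{ARS}, the flat bundle is acyclic on the links and the Laplacians of the links have no spectrum in $[0,4]$. In higher depth, trace expansions are known under spectral conditions on the links \cite{AG,HLV}, and Ludwig \cite{Lud2} has proposed a conjectural topological side. We know of no Cheeger--M\"uller theorem in higher depth, apart from special cases such as finite quotients of manifolds \cite{Luc}.

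Here we treat spaces of arbitrary depth in which every link is odd dimensional, as the section is in \eqref{HS}. We call a smoothly stratified space \emph{admissible} if its strata have even codimension and its links are orientable. We use \emph{even} metrics (Definition \ref{even}). Every admissible space carries such metrics, the basic ones being obtained by iterating $g_V+dx^2+x^2g_Z$. Forms take values in a flat orthogonal bundle $F$, which is defined on the regular part only and is omitted from the notation. The Laplace operator $\Delta$ is that of the $L^2$ de Rham complex, whose cohomology $H^*$ is the middle perversity intersection cohomology. We set
\[
t(s)=\frac12\sum_q(-1)^qq\,\zeta(s,\Delta^{(q)}),\qquad \log T=t'(0).
\]
Each theorem below includes the assertion that $t(s)$ is regular at $s=0$. The cone $C_lW$ has the metric $dx^2+x^2g$, $0<x\le l$, and $\zeta_{\rm cex}(s,\tilde\Delta^{(q)})$ is the zeta function of the coexact $q$-forms on $W$.

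\begin{theo}\label{t1}
Let $W$ be a compact oriented admissible space of dimension $2p-1$ with an even metric $g$, and let $r_q=\dim H^q(W)$. Then
\[
\log T_{\rm abs}(C_lW)=\frac12\sum_{q=0}^{p-1}(-1)^{q+1}r_q\log\frac{2(p-q)}{l}+\frac12\log T(W,l^2g)+{\rm S}(W,g),
\]
where
\[
{\rm S}(W,g)=\frac12\sum_{i=0}^{p-1}\frac{1}{2i+1}\binom{-1/2}{i}\Res_{s=i+\frac12}\ \sum_{q=0}^{2p-2}(-1)^q(q-p+1)^{2i}\zeta_{\rm cex}(s,\tilde\Delta^{(q)}).
\]
The poles in this formula are at most simple.
\end{theo}

For smooth $W$ and trivial coefficients, comparison with \eqref{HS} gives ${\rm S}=A_{\rm BM,abs}$. The spectral expression for this term in \cite{HS1} has coefficients defined by recursion; here they are the Taylor coefficients of $\frac12\operatorname{arsinh}$.

Our principal result identifies the middle term. The intersection R-torsion $I\tau$ is defined in Section \ref{sR}, from triangulations of the strata, the intersection complex, and orthonormal bases of harmonic forms.

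\begin{theo}\label{t2}
Let $X$ be a compact admissible space of odd dimension. For every even metric $g$ and every flat orthogonal bundle on the regular part,
\[
T(X,g)=I\tau(X,g).
\]
\end{theo}

\begin{corol}\label{c1}
In Theorem \ref{t1} one may replace $T(W,l^2g)$ by $I\tau(W,l^2g)$. If $X$ in Theorem \ref{t2} is oriented and $F=\R$, then
\[
T(X,g)=\prod_q\left(\frac{{\rm Reg}_q}{|IH^q(X;\Z)_{\rm tors}|}\right)^{(-1)^q},
\]
where ${\rm Reg}_q$ is the covolume of the image of $IH^q(X;\Z)$ in the space of harmonic $q$-forms.
\end{corol}

The formula of Br\"uning and Ma is not available when the boundary is singular. The last theorem shows that ${\rm S}$ is nevertheless a boundary anomaly: it disappears when the metric is a product near the boundary. Let $\tau(\HH)$ be the torsion, for the $L^2$ norms, of the cohomology sequence of the pair $(X,\partial X)$.

\begin{theo}\label{t3}
Let $X$ be a compact oriented admissible space of dimension $2p$ with boundary $W$, with an even metric that is a product near $W$. Then
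\[
\log T_{\rm abs}(X)=-\log T_{\rm rel}(X)=\frac12\log I\tau(W)+\frac12\log\tau(\HH).
\]
In particular, give $C_lW$ the metric $dx^2+\rho(x)^2g$, where $\rho>0$ is smooth, equal to $x$ near $0$, and constant near $l$. Then
\[
\log T_{\rm abs}=\frac12\sum_{q=0}^{p-1}(-1)^qr_q\log\int_0^l\left(\frac{\rho(x)}{\rho(l)}\right)^{2p-1-2q}dx+\frac12\log I\tau(W,\rho(l)^2g).
\]
\end{theo}

The analysis rests on the fact that the domain of $d$, unlike that of $\Delta$, does not depend on the metric. Functions of $\Delta$ therefore vary smoothly with the metric, whatever the indicial roots do; a similar observation is familiar for perturbed Hodge--Dirac operators \cite{AKM}. We combine this with finite propagation speed \cite{CGT} and the singular asymptotics lemma of Br\"uning and Seeley \cite{BS}, in an induction on the depth as in \cite{HLV}. The cancellation needed for Theorem \ref{t1} is a singular version of that of Patodi and Gilkey \cite{Gil}. For Theorem \ref{t2} we perform surgery on the lowest stratum. Surgery and doubling go back to \cite{Che1,Mul}, and the algebra is that of cut and paste invariants \cite{KKNO}. Our gluing formula adapts the deformation of Vishik \cite{Vis} and Lesch \cite{Les} to a cut that crosses the singular set.

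The parity hypothesis cannot simply be dropped: at an isolated singularity with even dimensional link, the Ray--Singer metric depends on the metric of the link \cite{MuV}. We do not treat the non orthogonal unimodular bundles allowed in \cite{ARS}. Nor do we compare $I\tau$ with the twisted torsions defined in \cite{Dar,Lud2}.

\section{Preliminaries and notation}

\subsection{Stratified spaces}\label{ss}

We use smoothly stratified spaces with control data, as in \cite[Section 2]{ALMP}. They and their isomorphisms are defined by induction on a bound $c$ for the codimension of the strata. For $c=0$ they are manifolds and diffeomorphisms. For $c>0$, a space $X$ of dimension $n$ is a second countable Hausdorff space with a closed subset $Y$, which is a manifold of dimension $b=n-c$, and with a structure of bound $c-1$ on $X-Y$. Each point of $Y$ has a chart
\[
V\times \mathring C_\epsilon Z,\qquad \mathring C_\epsilon Z=([0,\epsilon)\times Z)/(\{0\}\times Z),
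\]
where $V\subset\R^b$ is a ball and the \emph{link} $Z$ is a compact space of dimension $c-1$. The charts are diffeomorphisms on $Y$ and isomorphisms off $Y$. Near $Y$, the changes of chart have the form
\begin{equation}\label{change}
(y,x,z)\mapsto(y'(y),x,z'(y,z)),
\end{equation}
where $(y,z)\mapsto(y',z')$ is an isomorphism. An isomorphism of such spaces is a homeomorphism that is an isomorphism off $Y$ and has the form \eqref{change} near $Y$. The strata are the components of $Y$ and the strata of $X-Y$. The links of an admissible space are admissible and odd dimensional.

Iterating the charts gives \emph{corner coordinates} $(y_0,x_1,y_1,\dots,x_d,y_d)$, with $x_i\ge0$. Near a point where $x_i>0$, this coordinate is counted among the $y$ variables. The changes of coordinates are then triangular:
\begin{equation}\label{tri}
x_i'=x_i,\qquad y_i'=y_i'(y_0,\dots,y_i).
\end{equation}
If $X$ is compact, these coordinates present the regular part $X_{\rm reg}$, and likewise each stratum $Y$, as the interior of a compact manifold with corners. We write $\hat Y$ for the latter.

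A smooth function on $X_{\rm reg}$ is \emph{controlled} if near each singular point it is a smooth function of $y$ alone. Products $a(y)\psi(x)$, with $\psi=1$ near $0$, give controlled partitions of unity.

We write $X=X_1\cup_WX_2$ if an open subset of $X$ is identified with $(-1,1)\times W$, with $W$ compact, and $\{0\}\times W$ separates $X$ into $X_1$ and $X_2$. The pieces are \emph{spaces with boundary}, and $2X_i$ denotes the double of $X_i$. The double of a closed cone $C_lZ$ is denoted by $\Sigma Z$. Unless a boundary is mentioned, spaces have none.

\subsection{Even metrics}

In corner coordinates consider the coframe
\begin{equation}\label{frame}
dy_0,\qquad x_1\cdots x_{i-1}\,dx_i,\qquad x_1\cdots x_i\,dy_i\qquad(1\le i\le d).
\end{equation}

\begin{defi}\label{even}
A symmetric two tensor $g$ on $X_{\rm reg}$ is even if the following hold.
\begin{enumerate}
\item Its coefficients in \eqref{frame} extend smoothly across the hyperplanes $x_i=0$, in such a way that $g$ is invariant under each reflection $x_i\mapsto-x_i$.
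\item In each chart $V\times\mathring C_\epsilon Z$, its $dy\otimes dy$ part tends, as $x\to0$, to a tensor $g_V$ independent of $z$.
\end{enumerate}
It is an even metric if its matrix in \eqref{frame} is positive definite, also where some $x_i$ vanish.
\end{defi}

These conditions are invariant under \eqref{tri}. Even tensors form a module over the controlled functions, and $g_V+dx^2+x^2g_Z$ is an even metric if $g_Z$ is. So even metrics exist, and they can be chosen to be products near $W$ in a decomposition $X_1\cup_WX_2$. They form a convex set, and on a compact space any two are quasi-isometric. Another example is the hyperbolic cone metric $\cosh^2x\,dy^2+dx^2+\sinh^2x\,d\theta^2$, with any cone angle.

\subsection{Determinant lines}\label{det}

For a finite dimensional graded space $E$, put $\det E=\bigotimes_q(\Lambda^{\rm top}E^q)^{(-1)^q}$. A finite dimensional complex has a canonical isomorphism $\det C\cong\det H(C)$. A finite filtration of a complex, whose quotients $C_i$ have finite dimensional cohomology, gives $\det H(C)\cong\bigotimes_i\det H(C_i)$. These isomorphisms are natural and compatible with refinement, and two filtrations may be used in either order \cite{Mil,KM}. We only consider norms, so signs are ignored.

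\section{Zeta determinants of Hilbert complexes}

Let $(C,d)$ be a Hilbert complex \cite{BL}. Put $D=d+d^*$ and $\Delta=D^2$. Let $\Pi$ be the projection on $\ker D$, $N$ the degree operator, and $\Str=\Tr(-1)^N$. We call $C$ \emph{summable} if $(1+\Delta)^{-1}$ belongs to some Schatten class. The \emph{singular values} $\mu_{q,j}$ of degree $q$ are the square roots of the positive eigenvalues of $d^*d$ on $C^q$. Thus
\begin{equation}\label{ts}
t(s)=-\frac12\sum_{q,j}(-1)^q\mu_{q,j}^{-2s}.
\end{equation}
A \emph{family of inner products} is one of the form $\langle G_u\cdot,\cdot\rangle$, where $G_u$ is bounded, positive, invertible, of degree zero, and smooth in $u$ for the operator norm.

\begin{lem}\label{smooth}
A summable complex is summable for every member of a family of inner products. For a Schwartz function $f$, the operator $f(hD_u)$ is a smooth function of $u$ and $h>0$ with values in the trace class.
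\end{lem}

\begin{proof}
Summability means that $d$ has closed range, that $H(C)$ is finite dimensional, and that the partial inverse $K$ of $d$ lies in a Schatten class, say of integer exponent $e$. The orthogonal projection on a fixed closed subspace with inclusion $\iota$ is $\iota(\iota^*G_u\iota)^{-1}\iota^*G_u$, which is smooth in $u$. Let $P_u^{\rm im}$ and $P_u^{\ker}$ be the projections on the image and the kernel of $d$. Then
\[
K_u=(1-P_u^{\ker})KP_u^{\rm im},\qquad \Pi_u=P_u^{\ker}-P_u^{\rm im}.
\]
So $Q_u=K_u+G_u^{-1}K_u^*G_u$ is smooth in the Schatten class, and $\Pi_u$ is a smooth family of projections of finite rank. Since $Q_u$ inverts $D_u$ off its kernel,
\[
f(hD_u)=f(0)\Pi_u+(Q_u/h)^e\phi(Q_u/h),\qquad \phi(\tau)=\tau^{-e}f(1/\tau).
\]
The function $\phi$ is smooth on $\R$ and may be cut off outside the spectrum. Conjugate by $G_u^{1/2}$ to make $Q_u$ self adjoint. Fourier inversion and Duhamel's formula then show that $\phi(Q_u/h)$ is smooth in norm.
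\end{proof}

For the rest of this section fix an even Schwartz function $f$ with $f(0)=1$ and with $\hat f$ of compact support. Put $\ell(\mu)=\int_\mu^\infty f(v)\,dv/v$. After dilating $f$ we may assume $\ell(\mu)=-\log\mu+O(\mu^2)$ as $\mu\to0$. With $\beta=\Str(N\Pi)$, define
\begin{equation}\label{Th}
\log T_h=-\sum_{q,j}(-1)^q\ell(h\mu_{q,j})-\beta\log h,\qquad \|\cdot\|_h=T_h^{-1}|\cdot|,
\end{equation}
where $|\cdot|$ is the norm on $\det H(C)$ given by harmonic representatives. Then
\begin{equation}\label{dh}
h\partial_h\log T_h=-\Str(Nf(hD)).
\end{equation}
A summable complex is an orthogonal sum of harmonic lines and two term acyclic complexes. The tensor product of two of the latter has the same singular value in two consecutive degrees. Hence
\begin{equation}\label{prod}
\log T_h(C\otimes C')=\chi(C')\log T_h(C)+\chi(C)\log T_h(C'),
\end{equation}
and the same identity holds for $t(s)$.

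\begin{lem}\label{mellin}
Suppose that, as $h\to0$, $\log T_h=a+a'\log h+\sum_{j<0}h^jP_j(\log h)+O(h^{1/2})$, with finitely many polynomials $P_j$. Then $t(s)$ is regular at $0$, and $t'(0)=a$.
\end{lem}

\begin{proof}
For large $\Re s$,
\[
\int_0^\infty h^{2s-1}(\log T_h+\beta\log h)\,dh=2t(s)\int_0^\infty h^{2s-1}\ell(h)\,dh.
\]
Both integrals continue meromorphically to $\Re s>-1/4$. Their principal parts at $0$ are $a/(2s)-(a'+\beta)/(4s^2)$ and $1/(4s^2)$. So $2t(s)=-(a'+\beta)+2as+O(s^2)$.
\end{proof}

\begin{lem}\label{var}
For a family of inner products, $\partial_u\log\|\cdot\|_h=\frac12\Str(G_u^{-1}\dot G_uf(hD_u))$.
\end{lem}

\begin{proof}
Put $\gamma=G^{-1}\dot G$. The derivative of a harmonic representative is exact, so $\partial_u\log|\cdot|=\frac12\Str(\gamma\Pi)$.

On the fixed space $dC^q$ define $M_u$ by $\langle M_uv,v\rangle_u=\|K_uv\|_u^2$. Its eigenvalues are $\mu_{q,j}^{-2}$. Let $e$ be a coexact unit eigenvector, with $de=\mu e'$. Since $\dot K_ue'$ is closed, it is orthogonal to $K_ue'$. Differentiation therefore gives
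\[
\langle\dot Me',e'\rangle=\mu^{-2}\bigl(\langle\gamma e,e\rangle-\langle\gamma e',e'\rangle\bigr).
\]
The function $\phi(\tau)=\ell(h\tau^{-1/2})$ is smooth and flat at $0$, and $\tau\phi'(\tau)=\frac12f(h\tau^{-1/2})$. As in Lemma \ref{smooth}, $\Tr\phi(M_u)$ is smooth, with derivative $\Tr(\phi'(M)\dot M)$. Summing over $q$ gives $\partial_u\log T_h=-\frac12\Str(\gamma f(hD)(1-\Pi))$.
\end{proof}

\begin{lem}\label{ext}
Let $C'$ and $C''$ be summable. Let $B:C''\to C'$ be bounded, of degree one, preserve the domains, and satisfy $d'B+Bd''=0$. Let $C_v$ be the orthogonal sum $C'\oplus C''$ with differential $(a,c)\mapsto(d'a+vBc,d''c)$, and let $P'$ be the projection on $C'$. Then
\[
\log\frac{\|\cdot\|_{h,C_1}}{\|\cdot\|_{h,C'}\otimes\|\cdot\|_{h,C''}}=\int_0^1\Str\bigl(P'(f(hD_v)-f(hD_0))\bigr)\frac{dv}{v}.
\]
\end{lem}

\begin{proof}
$D_v$ is a bounded perturbation of $D_0$, so $C_v$ is summable. Let $\gamma(v)$ be the left side with $C_v$ in place of $C_1$. The map $(a,c)\mapsto(va,c)$ is an isomorphism $C_1\to C_v$, and it multiplies $\det H(C')\otimes\det H(C'')$ by $v^{\chi(C')}$. By Lemma \ref{var},
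\[
v\gamma'(v)=\Str(P'f(hD_v))-\chi(C').
\]
By the McKean--Singer identity, $\chi(C')=\Str(P'f(hD_0))$. It remains to show that $\gamma(v)\to0$ as $v\to0$.

Let $E_v\subset C_v$ be the subcomplex spanned by the eigenvectors of $D_v^2$ whose eigenvalues tend to zero. The other singular values contribute to \eqref{Th} a sum that converges to the sum for $C_0$. Each small singular value $\mu$ of degree $q$ contributes $(-1)^q(\log\mu+\log h)+o(1)$, and $\beta(C_v)-\beta(C_0)$ is the sum of the corresponding signs $(-1)^q$. Therefore $\|\cdot\|_{h,C_v}$ is $T_h(C_0)^{-1}(1+o(1))$ times the norm transported from $\det E_v$.

Let $E=\ker D_0$, with differential $(a,c)\mapsto(v\Pi'Bc,0)$. The map $(a,c)\mapsto(a-vK'Bc,c)$ is a chain map $E\to C_v$ inducing the identity on $H(C')$ and $H(C'')$. Its composite with the projection on $E_v$ is an isomorphism of complexes that tends to an isometry. By naturality, the resulting isomorphism
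\[
\det H(C')\otimes\det H(C'')=\det E\cong\det E_v\cong\det H(C_v)
\]
is the one that defines $\gamma(v)$. Hence $\gamma(v)\to0$.
\end{proof}

\section{Geometric setting and Laplace operator}

In this section the spaces are compact and admissible, and the metrics need only be quasi-isometric to even ones. Let $\Omega(X)$ be the complex of $F$-valued $L^2$ forms on $X_{\rm reg}$, with the maximal extension of $d$.

\subsection{The spectrum of the cone}

The next two statements are essentially due to Cheeger \cite{Che2,Che3}; for the second see also \cite[Section 4.3]{HS1}. We recall the argument, because we need it with coefficients and for a singular section. Let $j_{\nu,k}$ and $\hat j_{\nu,\alpha,k}$ be the positive zeros of $J_\nu(z)$ and of $\alpha J_\nu(z)+zJ_\nu'(z)$.

\begin{prop}\label{L2}
$\Omega(X)$ is summable, and $d_{\max}=d_{\min}$.
\end{prop}

\begin{lem}\label{cone}
Let $\dim W=m=2p-1$ and $\alpha_q=q-p+1$. The harmonic forms of $\Omega(C_lW)$ are the pull backs of the harmonic forms of $W$ of degree less than $p$. The singular values are as follows, with $k\ge1$.
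\begin{enumerate}
\item Each singular value $\mu$ of $W$ of degree $q$ gives $\hat j_{\nu,\alpha_q,k}/l$ in degree $q$ and $j_{\nu,k}/l$ in degree $q+1$, where $\nu=\sqrt{\mu^2+\alpha_q^2}$.
\item Each vector of a basis of $H^q(W)$ gives $\hat j_{|\alpha_q|,\alpha_q,k}/l$ in degree $q$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of both statements]
We use induction on the dimension. Assume the proposition for $W$. Expansion in eigenforms of $W$ splits $\Omega(C_lW)$ into maximal complexes of ordinary differential operators.

A pair of unit eigenforms with $de=\mu e'$ and $\deg e=q$ gives a complex in degrees $q,q+1,q+2$. In degree $q$,
\[
\|d(ue)\|^2=\int_0^l\bigl(|u'|^2+\mu^2x^{-2}|u|^2\bigr)x^{m-2q}dx.
\]
Because of the term $\mu^2x^{-2}$, cutting off at scale $\epsilon\to0$ converges in the graph norm. The same holds for the formal adjoint of $d$ in degree $q+2$. So the minimal and maximal extensions agree at the tip, and the Laplacians in degrees $q$ and $q+2$ are positive and of Friedrichs type there. They are Bessel operators of order $\nu$. The first has eigenfunctions $x^{\alpha_q}J_\nu(\lambda x)$ with the Neumann condition at $l$, and the second has the Dirichlet condition. This gives (1).

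A harmonic $q$-form gives the complex $u\mapsto u'$ with weight $x^{m-2q}$, whose exponent is odd. Functions vanishing near $0$ are again dense in the domain. For a positive exponent this follows by truncation and a logarithmic cutoff, and for a negative one from $u(0)=0$. Constants are square integrable exactly when $q<p$. This gives (2) and the harmonic forms.

The zeros grow at least linearly in $\mu+k$, so $\Omega(C_lW)$ is summable. Summability, and the equality of the two extensions away from $x=l$, pass to the product with a flat torus $\T^b$. They are invariant under quasi-isometry, by Lemma \ref{smooth}. They can also be checked locally with a partition of unity, since summability says that the inclusion of the domain of $D$ in $L^2$ lies in a Schatten class. Locally $X$ is a manifold or an open subset of some $\T^b\times\mathring C_\epsilon Z$, with $\dim Z<\dim X$. The proposition follows.
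\end{proof}

In particular, if $X$ is oriented, the Hodge star commutes with $\Delta$ and Poincar\'e duality holds for $H^*(X)$.

\subsection{Locality and gluing}

\begin{lem}\label{loc}
Let $\hat f$ be supported in $[-1,1]$. Let $U$ be an open subset common to two spaces, with the same metric and flat bundle. Then the two operators $f(hD)$ agree on forms whose support has distance greater than $h$ from the complement of $U$.
\end{lem}

\begin{proof}
This is the argument of \cite{CGT}. A bounded Lipschitz function $\phi$ preserves the domain of $D$, and $\|[D,\phi]\|\le\|d\phi\|_\infty$. By Gronwall's inequality, $\|e^{\lambda\phi}e^{i\xi D}e^{-\lambda\phi}\|\le e^{|\lambda\xi|\|d\phi\|_\infty}$. Letting $\lambda\to\infty$ shows that supports propagate with speed at most one. For $|\xi|\le h$, a solution of the wave equation on one space is therefore a solution on the other. Uniqueness and Fourier inversion finish the proof.
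\end{proof}

For a space with boundary, $\Omega(X_1)$ gives the absolute boundary condition. Let $\Omega_{\rm rel}(X_1)$ be the subcomplex of forms whose extension by zero across the boundary lies in the domain of $d$. If the metric is a product near the boundary, these two complexes are the even and the odd part of $\Omega(2X_1)$, and so they are summable.

\begin{prop}\label{glue}
Let $X=X_1\cup_WX_2$, with a product metric on a collar $(-3\epsilon,3\epsilon)\times W$. The sequence $0\to\Omega_{\rm rel}(X_1)\to\Omega(X)\to\Omega(X_2)\to0$ is exact, and for small $h$
\[
\|\cdot\|_{h,X}=e^{\gamma(h)}\,\|\cdot\|_{h,X_1,{\rm rel}}\otimes\|\cdot\|_{h,X_2},
\]
where $\gamma(h)$ depends only on the collar, with its metric and flat bundle. The same holds, with the same $\gamma$, if $X_2$ is a cylinder with either boundary condition at its far end.
\end{prop}

\begin{proof}
Let $x$ be the collar coordinate and $\sigma$ the reflection in it. Let $\psi(x)$ be an even cutoff, equal to $1$ near $0$ and supported in $|x|<\epsilon$. Define
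\[
\Phi_u:L^2(X_1)\oplus L^2(X_2)\to L^2(X),\qquad \Phi_u(a,c)=(a+u\psi\sigma^*c,\ c).
\]
Even reflection preserves the maximal domain. So $\Phi_1$ is an isomorphism onto $\Omega(X)$ of the complex $C_1$ of Lemma \ref{ext}, with $C'=\Omega_{\rm rel}(X_1)$, $C''=\Omega(X_2)$ and $B=d\psi\wedge\sigma^*$. This proves exactness.

The family $G_u=\Phi_u^*\Phi_u$, $0\le u\le1$, joins the direct sum inner product to that of $X$. Thus $\gamma(h)$ is the integral in Lemma \ref{ext} plus the integral over $u$ of the expression in Lemma \ref{var}. The operators $B$ and $G_u-1$ are supported in $|x|\le\epsilon$ and commute with functions of $|x|$. Apply the proof of Lemma \ref{loc} with $\phi$ a function of $|x|$. It gives a uniformly finite propagation speed in $|x|$ for all the complexes involved. Hence, for small $h$, $f(hD_v)-f(hD_0)$ kills the forms supported outside $|x|<2\epsilon$, and both integrands are determined by the collar.
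\end{proof}

\section{Zeta invariants of admissible spaces}

Throughout this section $X$ is compact, admissible and of dimension $n$, and $g$ is an even metric.

\subsection{The trace expansion}

Consider bundle endomorphisms
\[
A=a\,\A(g^{-1}g'),
\]
where $a$ is a controlled function, $g'$ is an even tensor, and $\A$ is a $GL_n$-equivariant polynomial map from matrices to degree preserving endomorphisms of the exterior algebra. Functions of $N$ are of this type. So is $(-1)^NG^{-1}\dot G$ for a family of even metrics.

\begin{prop}\label{heat}
For every even Schwartz function $f$ there are polynomials $P_j$ such that
\[
\Tr(Af(hD))\sim\sum_{j\ge0}h^{2j-n}P_j(\log h),\qquad h\to0.
\]
If $g$, $g'$ and $a$ depend smoothly on parameters, the expansion is locally uniform and may be differentiated in them any number of times.
\end{prop}

\begin{proof}
Assume first that $\hat f$ is supported in $[-1,1]$. We prove the statement, for all $X$ of dimension $n$, when the support of $a$ meets only strata of dimension at least $b$. The proof is by descending induction on $b$, and there is nothing to prove for $b>n$.

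Fix $\psi\in C_c^\infty[0,1)$ equal to $1$ near $0$, and put $\varphi=-x\psi'$. By a partition of unity and the inductive hypothesis, we may replace $a$ by $a(y)\psi(x/r_0)$ in a chart $V\times\mathring C_\epsilon Z$, with $\dim V=b$ and $r_0$ as small as we please. Note that $b\equiv n$ modulo $2$, and that on the chart $F$ is pulled back from $Z$. If $b=n$, the cone factor and the function $\Theta$ below are absent.

\emph{Rescaling.} Choose a smooth orthonormal frame for $g_V$. For $w\in V$ near the support of $a$, define on $U=\{|y|<L,\ x<L\}$
\[
\iota_r(y,x,z)=(\exp_w(ry),rx,z),\qquad g_r=r^{-2}\iota_r^*g,\qquad g_r'=r^{-2}\iota_r^*g'.
\]
The map $\iota_r^*$ multiplies the coframe \eqref{frame} by $r$, up to a smooth invertible matrix. So $g_r$ and $g_r'$ are even tensors depending smoothly on $w$ and on $r\in[-r_0,r_0]$. By condition (1) of Definition \ref{even}, the map $y\mapsto-y$ exchanges the tensors for $r$ and $-r$. The mixed coefficients of $g$ are odd in $x$, so by condition (2)
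\[
g_0=|dy|^2+\kappa_w,
\]
where $\kappa_w$ is a metric on the infinite cone, homogeneous of degree two. Take $L$ large and then $r_0$ small. The set $\{|y|\le1,\ x\le1\}$ then has distance greater than $1$ from the complement of $U$, for every $g_r$. Using a controlled cutoff on a slightly larger set, extend $g_r$ and $g'_r$ to smooth families on a fixed space $\T^b\times\Sigma Z$ containing $U$. Let $D_r$ be the corresponding operator.

\emph{Decomposition.} Let $\omega(|y|)$ be a smooth function on $\R^b$, of integral one and supported in the unit ball. The function
\[
\vartheta(y,r)=r^{-b}\int_V\omega({\rm dist}(y,w)/r)\,d{\rm vol}(w)
\]
extends to a smooth even function of $r$ with $\vartheta(y,0)=1$, as one sees in normal coordinates at $y$. Put $a_r=\iota_r^*(a/\vartheta(\cdot,r))$ and, for $0<\eta\le1$,
\[
\Theta(r,\eta)=\int_V\Tr\bigl(\omega(|y|)\varphi(x)a_r\,\A(g_r^{-1}g_r')f(\eta D_r)\bigr)\,d{\rm vol}(w).
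\]
Define $\Theta_0(r)$ in the same way, with $\psi$ in place of $\varphi$ and $\eta=1$. We have
\[
\psi(x/r_0)=\psi(x/h)+\int_h^{r_0}\varphi(x/r)\frac{dr}r.
\]
In the piece of scale $r$, insert $\vartheta/\vartheta$, rescale by $\iota_r$, and apply Lemma \ref{loc}. This gives the exact identity
\begin{equation}\label{dec}
\Tr(Af(hD))=h^{-b}\Theta_0(h)+\int_h^{r_0}r^{-b}\Theta(r,h/r)\frac{dr}r.
\end{equation}
By Lemma \ref{smooth}, $\Theta_0$ and $\Theta$ are smooth, also at $r=0$. By Lemma \ref{loc} and the symmetry $y\mapsto-y$, they are even in $r$. The support of $\varphi$ meets only strata of dimension greater than $b$. So the inductive hypothesis, with $(w,r)$ among the parameters, gives an expansion of $\Theta$ as $\eta\to0$. Taylor's formula for $\Theta_0$ and Lemma \ref{sal} complete the induction.

For general $f$, a dyadic decomposition of $\hat f$ gives $f(\lambda)=\sum_{i\ge0}f_i(2^i\lambda)$. Here the $\hat f_i$ are even, supported in $[-1,1]$, and $O(2^{-iM})$ in $C^M$ for every $M$. By the Banach--Steinhaus theorem, each coefficient and each remainder estimate obtained above is bounded by some $C^M$ norm of the Fourier transform. Remainder estimates of positive order hold trivially for $h\ge1$. The expansions can therefore be summed over $i$.
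\end{proof}

\begin{corol}\label{inv}
If $n$ is odd, then $\log T_h$ has an expansion consisting of the constant $\log T$ and of terms $h^jP_j(\log h)$ with $j$ odd. The function $t(s)$ is regular at $0$. The Ray--Singer metric $\|\cdot\|_{\rm RS}=T^{-1}|\cdot|$ on $\det H^*(X)$ does not depend on the even metric.
\end{corol}

\begin{proof}
Integrate \eqref{dh} and use Lemma \ref{mellin}. Now join two even metrics by a segment. By Lemma \ref{var} and Proposition \ref{heat}, the change of $\log\|\cdot\|_h$ has an expansion with odd exponents only. Its constant term, which is the change of $\log\|\cdot\|_{\rm RS}$, vanishes.
\end{proof}

\subsection{A cancellation}

Put $\zeta_A(s)=\Str(A\Delta^{-s})$, the kernel being omitted. Then
\begin{equation}\label{mel}
\int_0^\infty h^{2s-1}\Str\bigl(Af(hD)(1-\Pi)\bigr)dh=\zeta_A(s)\int_0^\infty h^{2s-1}f(h)\,dh.
\end{equation}
For $f(\lambda)=e^{-\lambda^2}$ the last integral is $\Gamma(s)/2$. So $\zeta_A$ is meromorphic, by Proposition \ref{heat}. For $k\ge0$, the bound $\Str(Ae^{-h^2\Delta})=O(h^{-k})$ says that $\Gamma(s)\zeta_A(s)$ is holomorphic for $\Re s>k/2$, with at most a simple pole at $k/2$. By \eqref{mel}, it implies the same bound for every $f$.

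\begin{prop}\label{pat}
For every controlled $a$, every even Schwartz function $f$, and every integer $k\ge0$,
\[
\Str(aN^kf(hD))=O(h^{-k}).
\]
\end{prop}

\begin{proof}
We use induction on $n$ and, for fixed $n$, the descending induction of the previous proof, whose notation we keep. As there, we may assume that $\hat f$ is supported in $[-1,1]$.

Fix $w$, and expand $g_r-g_0$ and $a_r$ in powers of $r$. Each coefficient is a sum of monomials in the $y_c$ and $dy_c$, $1\le c\le b$, multiplied by tensors on the cone. We call the power of $r$ the \emph{weight} of the monomial. A monomial of $g_r$ contains $x^ey^Idy^J$, with $|J|\le2$, and $2-|J|$ elements of the coframe \eqref{frame} of the cone. Its weight is $e+|I|$, and it has $|I|+|J|$ indices. By evenness, $e\equiv|J|$ modulo $2$. So the number of indices is at most the weight, unless $e=0$ and $|J|=2$. In that case the monomial comes from $g_V$ in normal coordinates; its weight is at least two, and the number of indices is the weight plus two. For a monomial of $a_r$ the number of indices is at most the weight. Thus the number of indices is always at most twice the weight. In positive weight, equality holds only for the quadratic terms of $g_V$.

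Give the monomials independent coefficients. By Lemma \ref{smooth}, the coefficient of $r^i$ in the integrand of $\Theta$ or $\Theta_0$ is a sum of mixed derivatives at zero with respect to these coefficients. Each derivative involves a list of monomials of total weight $i$, and may be computed with all the other monomials set to zero. Such a derivative vanishes in two cases.
\begin{enumerate}
\item Some index $c$ occurs an odd number of times in the list. This follows from the reflection $y_c\mapsto-y_c$ and Lemma \ref{loc}.
\item The number $o$ of indices that do not occur exceeds $k$. By Lemma \ref{loc} we may then compute on a product with a flat torus $\T^o$. The Laplacian and multiplication by functions act trivially on the factor $\Lambda^*\R^o$ of the forms. The supertrace over this factor vanishes, because $\sum_j(-1)^j\binom oj(j+q)^k=0$ for every $q$.
\end{enumerate}
In a list that escapes (1), at most $i$ distinct indices occur. Hence the Taylor coefficients of $\Theta$ and $\Theta_0$ of order $i<b-k$ vanish. That of order $b-k$ involves only $a(w)$, the metric $\kappa_w$, and the curvature of $g_V$ at $w$.

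If $b=n$, this proves the claim. Otherwise $\Theta=O(\eta^{-k})$ by induction, and \eqref{dec} and Lemma \ref{sal} give
\begin{equation}\label{log}
\Str(aN^kf(hD))=h^{-k}\log\frac1h\int_Va(w)c(w)\,d{\rm vol}(w)+O(h^{-k}).
\end{equation}
Here $c$ is continuous, vanishes if $b<k$, and depends on the metric only through $\kappa_w$ and the curvature of $g_V$ at $w$. We show that $c=0$.

Give $\Sigma Z$ an even metric equal to $\kappa_w$ near both tips. If $b=k=0$, then $\Str f(hD)=2c\log(1/h)+O(1)$ on $\Sigma Z$. The left side is the Euler characteristic, so $c=0$.

If $0<b<n$, embed a neighbourhood of $w$ in $(V,g_V)$ isometrically in a closed $b$-manifold $M$. The proposition holds on $M$ and on $\Sigma Z$, which have dimension less than $n$. On $M\times\Sigma Z$ the heat operator is a tensor product and $N=N_M+N_{\Sigma Z}$. So the bound holds there for the Gaussian and for functions $a(y)\psi(x/r_0)$, and then for every $f$ by \eqref{mel}. Since $a$ is arbitrary, the function $c$ of this product vanishes, by \eqref{log}. Its value at $w$ is our $c(w)$.
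\end{proof}

\section{The torsion zeta function of the cone, and the proof of Theorem \ref{t1}}

Let $m=2p-1$, and write $\zeta_q(s)=\zeta_{\rm cex}(s,\tilde\Delta^{(q)})$. By Proposition \ref{heat}, this series converges for $\Re s>m/2$.

\begin{lem}\label{Z}
The function $Z_i(s)=\sum_q(-1)^q\alpha_q^i\zeta_q(s)$ is meromorphic. It is holomorphic for $\Re s>(i+1)/2$, and has at most a simple pole at $(i+1)/2$.
\end{lem}

\begin{proof}
Choose a polynomial $P$ of degree $i+1$ with $P(q)-P(q+1)=\alpha_q^i$. Then $Z_i(s)=\Str(P(N)\tilde\Delta^{-s})$, and Proposition \ref{pat} applies.
\end{proof}

By \eqref{ts} and Lemma \ref{cone}, $t(s)=l^{2s}(t_{\rm har}(s)+t_{\rm cex}(s))$, where
\begin{align*}
t_{\rm har}(s)&=-\frac12\sum_{q=0}^m(-1)^qr_q\sum_k\hat j_{|\alpha_q|,\alpha_q,k}^{-2s},\\
t_{\rm cex}(s)&=-\frac12\sum_{q=0}^{m-1}(-1)^q\sum_\mu\sum_k\bigl(\hat j_{\nu,\alpha_q,k}^{-2s}-j_{\nu,k}^{-2s}\bigr),
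\end{align*}
and $\mu$ runs over the singular values of $W$ of degree $q$.

\subsection{The function $t_{\rm har}(s)$}

This part is as in \cite{HS1}. Let $q<p$. By the recurrence relations, the zeros of degree $q$ are those of $J_{p-q}$, and the zeros of degree $m-q$ are those of $J_{p-q-1}$. Since $r_q=r_{m-q}$,
\[
t_{\rm har}=-\frac12\sum_{q<p}(-1)^qr_q(z_{p-q}-z_{p-q-1}),\qquad z_\nu(s)=\sum_kj_{\nu,k}^{-2s}.
\]
It is known \cite{Spr1} that $z_\nu(0)=-\frac\nu2-\frac14$ and $z_\nu'(0)=\log(2^{\nu-1/2}\Gamma(\nu+1)/\sqrt\pi)$. Hence
\begin{equation}\label{har}
(l^{2s}t_{\rm har})'(0)=\frac12\sum_{q<p}(-1)^{q+1}r_q\log\frac{2(p-q)}l.
\end{equation}

\subsection{The function $t_{\rm cex}(s)$}

As in \cite{HS1,Ver1}, we subtract a uniform asymptotic expansion. We obtain it from a Riccati equation, and we expand in terms of $\mu$ rather than $\nu$. Put
\[
\xi=z^2,\qquad R=\sqrt{\xi+\mu^2},\qquad \tau=\frac{\mu^2}{R^2},\qquad \Lambda_\alpha=\alpha+\frac{zI_\nu'(z)}{I_\nu(z)},\qquad \nu=\sqrt{\mu^2+\alpha^2}.
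\]
Hadamard factorization and the Bessel equation give
\begin{equation}\label{ric}
\Lambda_\alpha=(\alpha+\nu)\prod_k\frac{1+\xi/\hat j_{\nu,\alpha,k}^2}{1+\xi/j_{\nu,k}^2},\qquad z\partial_z\Lambda_\alpha+\Lambda_\alpha^2-2\alpha\Lambda_\alpha=R^2.
\end{equation}

\begin{lem}\label{wkb}
There are polynomials $Q_j(\alpha,\tau)$, even in $\alpha$ and of degree less than $j$ in $\alpha$, with the following properties. They vanish at $\tau=1$. The coefficient of $\alpha^{2i}$ in $Q_{2i+1}$ is $-\frac12\binom{-1/2}i(1-\tau)$. The function
\[
E=\tfrac12\log(\Lambda_\alpha\Lambda_{-\alpha})-\log R-\sum_{j=1}^mR^{-j}Q_j(\alpha,\tau)
\]
vanishes at $\xi=0$. For every $M\ge0$, $\partial_\xi^ME=O(R^{-m-1-2M})$, uniformly for $\xi\ge0$ and $\mu$ bounded away from zero.
\end{lem}

\begin{proof}
We have $z\partial_zR=(1-\tau)R$ and $z\partial_z\tau=-2\tau(1-\tau)$. So the Riccati equation has a unique formal solution $\sum_{j\ge0}R^{1-j}\lambda_j(\alpha,\tau)$ with $\lambda_0=1$. Here $\lambda_j$ is a polynomial of degree at most $j$ in $\alpha$.

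Let $\Lambda^J$ be the sum over $j\le J$. The difference $\delta=\Lambda_\alpha-\Lambda^J$ satisfies
\[
z\partial_z\delta+(\Lambda_\alpha+\Lambda^J-2\alpha)\delta=O(R^{1-J}).
\]
Since $\Lambda_\alpha>0$, the coefficient of $\delta$ is at least $R/2$ when $R\ge R_0$. For large $R_0$ and $C$, the functions $\pm CR^{-J}$ are therefore barriers. The bound $|\delta|<CR^{-J}$ holds at $z=0$ by the equation, and for $R\le R_0$ by compactness. So it holds everywhere.

Take logarithms and the even part in $\alpha$. This defines the $Q_j$, with an error $E_J=O(R^{-J-1})$ after $J$ terms. At $z=0$ we have $\Lambda_\alpha\Lambda_{-\alpha}=\mu^2$. So $Q_j(\alpha,1)=0$, and $E$ vanishes there.

The terms of degree $j$ in the $\lambda_j$ solve the equation without its derivative term. They add up to $\Lambda^{(0)}=\alpha+\sqrt{R^2+\alpha^2}$. The terms of degree $j-1$ add up to the solution of $z\partial_z\Lambda^{(0)}+2(\Lambda^{(0)}-\alpha)\Lambda^{(1)}=0$, which is $\Lambda^{(1)}=-z^2/(2R^2+2\alpha^2)$. The even part of $\log\Lambda^{(0)}$ is $\log R$. The even part of $\Lambda^{(1)}/\Lambda^{(0)}$ is $-\frac12(1-\tau)(R^2+\alpha^2)^{-1/2}$. This proves the assertions on the degree and on the top coefficient.

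The numbers $\hat j_k^2$ and $j_k^2$ are the Neumann and Dirichlet eigenvalues of one Sturm--Liouville operator, which is bounded below by $\mu^2$. So $\mu\le\hat j_1<j_1<\hat j_2<\cdots$. By \eqref{ric}, for $M\ge1$ the derivative $\partial_\xi^M\log\Lambda_\alpha$ is an alternating series, bounded by $(M-1)!R^{-2M}$. Rescale the interval $[\xi,\xi+R^2]$ to unit length. There $E_J=O(R^{-J-1})$, and its derivative of order $2M$ is $O(1)$. By the Landau--Kolmogorov inequality, its derivative of order $M$ is $O(R^{-(J+1)/2})$. Take $J=2m+1$, and differentiate the terms with $m<j\le J$ directly.
\end{proof}

Fix a large integer $M$ and put
\[
\M[\phi](s)=\frac{(-1)^{M-1}}{\Gamma(s)\Gamma(M-s)}\int_0^\infty\xi^{M-1-s}\partial_\xi^M\phi\,d\xi.
\]
Euler's beta integral gives
\begin{equation}\label{beta}
\M[\log(\xi+\lambda)]=\lambda^{-s},\qquad \M[R^{-j}\tau^k]=-\frac{\Gamma(s+k+j/2)}{\Gamma(s)\Gamma(k+j/2)}\,\mu^{-2s-j}.
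\end{equation}
So, for $1/2<\Re s<M$, the sum over $k$ in $t_{\rm cex}$ is $\M[\log\Lambda_{\alpha_q}]$. By Hodge duality the degrees $q$ and $m-1-q$ have the same singular values. They have the same parity, and $\alpha_{m-1-q}=-\alpha_q$. We may therefore replace $\log\Lambda_\alpha$ by its even part, and treat the three pieces of Lemma \ref{wkb} separately.

The piece $\log R$ contributes $-\frac14\sum_q(-1)^q\zeta_q(s)=\frac12t_W(s)$, where $t_W$ is the torsion zeta function of $(W,g)$.

For the piece $E$, the integral in $\M$ is $O(\mu^{-2\Re s-m-1})$. Its sum over $\mu$ is holomorphic for $-1/2<\Re s<M$. At $s=0$ each integral is a multiple of $E|_{\xi=0}=0$. Together with the factor $1/\Gamma(s)$, this shows that $E$ contributes $O(s^2)$.

Finally, consider a term $\alpha^{2i}P(\tau)R^{-j}$ of $R^{-j}Q_j$. Since $P(1)=0$, by \eqref{beta} it contributes $Z_{2i}(s+j/2)$ times a function that is $O(s^2)$. By Lemma \ref{Z}, the contribution is $O(s^2)$ unless $j=2i+1$. In that case $P=-\frac12\binom{-1/2}i(1-\tau)$, and
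\[
\M[R^{-j}(1-\tau)]=\frac{2s}{j}\,\frac{\Gamma(s+j/2)}{\Gamma(s)\Gamma(j/2)}\,\mu^{-2s-j}.
\]
The contribution is then $\frac s{2j}\binom{-1/2}i\Res_{j/2}Z_{2i}+O(s^2)$. Altogether,
\[
t_{\rm cex}(s)=\tfrac12t_W(s)+s\,{\rm S}(W,g)+O(s^2).
\]
The function $l^{2s}t_W(s)$ is the torsion zeta function of $(W,l^2g)$, and it is regular at zero by Corollary \ref{inv}. With \eqref{har}, this proves Theorem \ref{t1}.\qed

\section{The intersection R-torsion}\label{sR}

Let $\LL$ be the complex of sheaves on $X$ of the forms that, locally on $X$, lie in the maximal domain of $d$. It is fine, and its global cohomology is $H^*(X)$. Let $Y$ be a stratum with link $Z$ of dimension $2p-1$. By Lemma \ref{cone} and the K\"unneth formula, the cohomology sheaves $\HH^q$ of $\LL$ are locally constant on $Y$. Their stalks vanish for $q\ge p$. For $q<p$, restriction to a deleted neighbourhood identifies them with $H^q(Z)$. These are the axioms that characterize, up to quasi-isomorphism, the middle perversity intersection complex with coefficients in $F$ \cite{GM}, placed here so that $F$ has degree zero. What follows depends only on the quasi-isomorphism class of $\LL$.

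Consider the flat line bundle $\lambda_Y=\det\HH^*|_Y$. On a regular stratum it is $\det F$.

\begin{lem}\label{uni}
Each $\lambda_Y$ has a flat norm.
\end{lem}

\begin{proof}
The monodromy along a loop is induced by an automorphism of $(Z,F)$. Let $\delta_q$ be the absolute value of its determinant on $H^q(Z)$. By Corollary \ref{inv} the automorphism preserves the Ray--Singer metric of $Z$, so $\prod_q\delta_q^{(-1)^q}=1$. Poincar\'e duality gives $\delta_q\delta_{2p-1-q}=1$. Hence $\prod_{q<p}\delta_q^{2(-1)^q}=1$.
\end{proof}

\begin{lem}[Sullivan \cite{Sul}]\label{euler}
If $X$ is compact, admissible and odd dimensional, then $\chi(\hat Y,\partial\hat Y)=0$ for every stratum $Y$.
\end{lem}

\begin{proof}
Since $\dim Y$ is odd, $\chi(\hat Y,\partial\hat Y)=-\frac12\chi(\partial\hat Y)$. The part of $\partial\hat Y$ over a lower stratum is a bundle with compact fibre. By induction on the dimension, its compactly supported Euler characteristic is zero.
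\end{proof}

Let $X$ be as in Lemma \ref{euler}, and choose smooth triangulations of the $\hat Y$. Filter $X$ by the dimension of the strata, and $\LL$ by its truncations. After passing to Godement resolutions, Section \ref{det} gives
\begin{equation}\label{R}
\det H^*(X)\cong\bigotimes_Y\bigotimes_q\bigl(\det H^*(\hat Y,\partial\hat Y;\HH^q)\bigr)^{(-1)^q}\cong\bigotimes_Y\bigotimes_{\sigma\not\subset\partial\hat Y}\lambda_Y(\sigma)^{(-1)^{\dim\sigma}}.
\end{equation}
Here $\sigma$ runs over the simplices of $\hat Y$, and $\lambda_Y(\sigma)$ is the line of flat sections over $\sigma$.

\begin{defi}
The intersection Reidemeister metric $\|\cdot\|_{\rm R}$ is the norm on $\det H^*(X)$ induced through \eqref{R} by flat norms on the $\lambda_Y$. The intersection R-torsion is $I\tau(X,g)=|\cdot|/\|\cdot\|_{\rm R}$.
\end{defi}

Multiplying the norm of $\lambda_Y$ by $c$ multiplies $\|\cdot\|_{\rm R}$ by $c^{\chi(\hat Y,\partial\hat Y)}=1$. Two smooth triangulations have isomorphic subdivisions, and a subdivision has trivial Whitehead torsion \cite{Mil}. So a change of triangulation affects \eqref{R} only through signs and monodromies of the $\lambda_Y$, which preserve the norms. Thus $\|\cdot\|_{\rm R}$ depends only on the stratified space and on $F$.

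For a manifold, $I\tau$ is the torsion of \cite{RS}. If there is one singular stratum and $F$ is acyclic on its link, $I\tau$ is the R-torsion of the resolved manifold relative to its boundary, which is the invariant of \cite{ARS}.

\section{The proof of Theorem \ref{t2}}

For $X$ compact, admissible and odd dimensional, put
\[
\delta(X)=\log\frac{\|\cdot\|_{\rm RS}}{\|\cdot\|_{\rm R}}=\log I\tau(X,g)-\log T(X,g).
\]
By Corollary \ref{inv}, this number depends only on the isomorphism class of $(X,F)$. It is additive under disjoint union. We must show that it is zero.

\begin{lem}\label{cut}
$2\delta(X_1\cup_WX_2)=\delta(2X_1)+\delta(2X_2)$.
\end{lem}

\begin{proof}
Choose an even metric that is a product near $W$. Choose flat norms on the $\lambda_Y$, and triangulations in which both halves of each $\hat Y$ are subcomplexes. Use the doubled data on $2X_1$ and $2X_2$.

Restriction from a collar thickening of $X_2$ to $X_2$ is a quasi-isomorphism, by the homotopy formula in the collar. By the five lemma, the cohomology sequence of Proposition \ref{glue} is then the sequence relating $H_c^*(X-X_2;\LL)$, $H^*(X;\LL)$ and $H^*(X_2;\LL)$. The construction \eqref{R} applies to the first and the third of these, using respectively the simplices outside and inside $X_2$. By Section \ref{det}, the resulting norms satisfy
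\[
\|\cdot\|_{{\rm R},X}=\|\cdot\|_{{\rm R},X_1,{\rm rel}}\otimes\|\cdot\|_{{\rm R},X_2}.
\]
Write $\delta_h=\log(\|\cdot\|_h/\|\cdot\|_{\rm R})$. For small $h$ and all $i,j\in\{1,2\}$, Proposition \ref{glue} gives
\[
\delta_h(X_i\cup_WX_j)=\delta_h(X_i,{\rm rel})+\delta_h(X_j)+\gamma(h).
\]
Hence $2\delta_h(X_1\cup_WX_2)=\delta_h(2X_1)+\delta_h(2X_2)$. Take constant terms as $h\to0$.
\end{proof}

\begin{lem}\label{triv}
Let $M$ be a closed odd dimensional manifold and $L$ a compact admissible space of even dimension. If $F$ is pulled back from $L$, then $\delta(M\times L)=0$.
\end{lem}

\begin{proof}
Since $\chi(M)=0$, for every finite dimensional graded space $E$ there is a canonical isomorphism
\[
\det(H^*(M)\otimes E)\cong(\det H^*(M))^{\chi(E)},
\]
compatible with exact sequences in $E$. For a product metric, \eqref{prod} shows that the Ray--Singer metric of $M\times L$ is the power $\chi(H^*(L))$ of that of $M$.

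By the K\"unneth formula, the exact sequences in the first step of \eqref{R} are those of $L$ tensored with $H^*(M)$. In the second step we may use product cells on each $M\times\hat Y$. So the Reidemeister metric of $M\times L$ is the same power of that of $M$. The two metrics of $M$ agree, by the theorem of Cheeger and M\"uller.
\end{proof}

\begin{prop}\label{bundle}
Let $E\to Y$ be a bundle over a closed connected manifold of odd dimension $b$. Suppose that the fibre $L$ is compact, admissible and even dimensional, and that the local trivializations are isomorphisms. Then $\delta(E)=0$ for every $F$.
\end{prop}

\begin{proof}
For a smooth map $\phi:M\to Y$ from a closed $b$-manifold, put $\delta(M,\phi)=\delta(\phi^*E)$, with the pulled back flat bundle.

This number depends only on the homotopy class of $\phi$. Indeed, for a bundle over $M\times[0,1]$, lift the unit vector field of $[0,1]$ in local trivializations, and patch with a partition of unity on the base. By \eqref{tri}, in corner coordinates the result has the form $\sum_iv_i(y_0,\dots,y_i)\partial_{y_i}$. Its flow is therefore an isomorphism between the two ends, and parallel transport carries $F$ along. So $\delta(M,\phi)$ is defined for continuous $\phi$. By Lemma \ref{triv}, it vanishes if the image of $\phi$ lies in a disc.

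For a compact $b$-manifold $P$ with a map to $Y$, put $e(P)=\frac12\delta(2P)$, where the double is mapped to $Y$ by folding. Suppose that $M=P\cup_\partial P'$. After a homotopy, the map is constant in the normal direction of the cut. Lemma \ref{cut} then gives
\begin{equation}\label{sk}
\delta(M)=e(P)+e(P').
\end{equation}

Choose a handle decomposition of $Y$. Let $P\subset P'\subset Y$ be consecutive stages, differing by a handle $D^k\times D^{b-k}$. Identify $2P$ with $\partial(P\times[0,1])$, and likewise for $P'$, with corners rounded. Then, for some $Q$,
\[
2P=Q\cup(S^{k-1}\times D^{b-k+1}),\qquad 2P'=Q\cup(D^k\times S^{b-k}).
\]
The two maps to $Y$ agree on $Q$, and they send the other two pieces into the handle, which is a disc. So $e$ vanishes on those pieces, and \eqref{sk} gives $\delta(2P)=e(Q)=\delta(2P')$. Starting from the empty set, we reach $\delta(Y\sqcup Y)=0$. This says that $2\delta(E)=0$.
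\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We use descending induction on the least dimension $b$ of a stratum, which is odd. If $b=\dim X$, then $X$ is a manifold, and the result is the classical one. Otherwise the union $Y$ of the strata of dimension $b$ is a closed manifold. By \eqref{change}, the function $x$ and the projection to $Y$ are well defined near $Y$. For small $\epsilon$, the set $X_1=\{x\le\epsilon\}$ is a bundle of cones over $Y$. Let $X_2$ be the closure of its complement.

Over each component of $Y$, the double $2X_1$ is a bundle with fibre $\Sigma Z$. So $\delta(2X_1)=0$ by Proposition \ref{bundle}. All strata of $2X_2$ have dimension greater than $b$, so $\delta(2X_2)=0$ by induction. By Lemma \ref{cut}, $\delta(X)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The first assertion is immediate. For a finitely generated graded abelian group $\Gamma$, norm $\det(\Gamma\otimes\R)$ so that an integral basis has norm $\prod_q|\Gamma^q_{\rm tors}|^{(-1)^q}$. These norms are invariant under automorphisms. They are multiplicative in short exact sequences, and so they are compatible with the isomorphisms of Section \ref{det}.

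For $F=\R$, the complex $\LL$ is quasi-isomorphic to the integral intersection complex tensored with $\R$. The integral stalks give flat norms on the $\lambda_Y$, and every step of \eqref{R} is defined over $\Z$. Hence $\|\cdot\|_{\rm R}$ is the norm attached to $IH^*(X;\Z)$. The $L^2$ norm of an integral basis is $\prod_q{\rm Reg}_q^{(-1)^q}$, and the formula follows from Theorem \ref{t2}.
\end{proof}

\section{The proof of Theorem \ref{t3}}

Write $X=X_1\cup_WX_2$, where $X_2$ is a short cylinder at the boundary. Apply Proposition \ref{glue} twice, with the absolute and with the relative condition on $\partial X$. By duality, $\chi(H^*(W))=0$. So by \eqref{prod}, in the first case the cylinder has the cohomology and the norm $\|\cdot\|_h$ of $W$. In the second case it is acyclic, with $T_h=1$. Dividing the two identities gives
\[
\|\cdot\|_{h,X}=\|\cdot\|_{h,X,{\rm rel}}\otimes\|\cdot\|_{h,W}.
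\]
By definition $\tau(\HH)=|\cdot|_X/(|\cdot|_{X,{\rm rel}}\otimes|\cdot|_W)$, so this reads
\[
\log T_h(X)-\log T_h(X,{\rm rel})=\log T_h(W)+\log\tau(\HH).
\]
As in the smooth case \cite{Luc}, the Hodge star of $2X$ exchanges even and odd forms. So the absolute singular values of degree $q$ are the relative ones of degree $2p-1-q$. Thus $t_{\rm abs}=-t_{\rm rel}$, and $\log T_h(X)+\log T_h(X,{\rm rel})$ is a multiple of $\log h$. The first formula now follows from Lemma \ref{mellin}, Corollary \ref{inv} and Theorem \ref{t2}.

For the cone, the sequence $\HH$ splits into the restriction isomorphisms $H^q(X)\to H^q(W)$ and the connecting isomorphisms $H^{m-q}(W)\to H^{m-q+1}_{\rm rel}(X)$, with $q<p$ and $m=2p-1$. The harmonic $q$-forms of $X$ are pulled back from $W$. So restriction divides their squared norm by
\[
c_q=\int_0^l\bigl(\rho(x)/\rho(l)\bigr)^{m-2q}dx.
\]
By Stokes' formula in the collar, the connecting map is, up to sign, the transpose of restriction under Poincar\'e duality. Each of the two maps therefore contributes $\frac12(-1)^qr_q\log c_q$ to $\log\tau(\HH)$. This gives the second formula.\qed

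\appendix
\section{Singular asymptotics}

We used the following form of the lemma of Br\"uning and Seeley \cite{BS}.

\begin{lem}\label{sal}
Let $0\le b\le n$, with $b\equiv n$ modulo $2$. Let $\Theta(r,\eta)$ be smooth for $|r|\le r_0$ and $0<\eta\le1$, and even in $r$. Suppose that $\Theta\sim\sum_{j\ge0}\eta^{2j-n}P_j(r,\log\eta)$ as $\eta\to0$, with $P_j$ polynomial in $\log\eta$, uniformly and with all derivatives in $r$. Then
\[
I(h)=\int_h^{r_0}r^{-b}\Theta(r,h/r)\frac{dr}r\sim\sum_{j\ge0}h^{2j-n}\tilde P_j(\log h)
\]
for some polynomials $\tilde P_j$. Smooth dependence on further parameters is preserved.

Suppose also that $\Theta=c(r)\eta^{-k}+o(\eta^{-k})$ for some $k\ge0$, and that the Taylor coefficients of $\Theta$ in $r$ of order less than $b-k$ vanish. Then
\[
I(h)=c_{b-k}\,h^{-k}\log(1/h)+O(h^{-k}),
\]
where $c_i$ is the coefficient of $r^i$ in $c(r)$, and $c_i=0$ for $i<0$.
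\end{lem}

\begin{proof}
Fix an integer $M\ge1$ and write $\Theta=\sum_{i<M+b}r^i\theta_i(\eta)+r^{M+b}\theta(r,\eta)$. Only even $i$ occur, and $\theta_i$ and $\theta$ have expansions of the same type as $\Theta$. The $i$-th term contributes
\begin{equation}\label{term}
h^{i-b}\int_{h/r_0}^1\eta^{b-i}\theta_i(\eta)\frac{d\eta}\eta.
\end{equation}
Integrating the expansion of $\theta_i$ gives an expansion of \eqref{term}, with exponents $i-b$ and $2j-n$.

Expand $\theta$ up to an error $O(\eta^{M-1/2})$, which contributes $O(h^{M-1/2})$. A term $\eta^eP(r,\log\eta)$ with $e<M$ contributes
\[
h^e\int_0^{r_0}r^{M-e}P(r,\log h-\log r)\frac{dr}r+O(h^{M-1/2}).
\]
This proves the first assertion. All the steps commute with differentiation in parameters.

Under the additional hypotheses, the contributions of $\theta$ are $O(h^{-k})$, and so is \eqref{term} for $i>b-k$. For $i=b-k$ it equals $h^{-k}(c_{b-k}\log(1/h)+O(1))$.
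\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} P. Albin and J. Gell-Redman, \emph{The index formula for families of Dirac type operators on pseudomanifolds}, J. Differential Geom. 125 (2023).

\bibitem{ALMP} P. Albin, E. Leichtnam, R. Mazzeo and P. Piazza, \emph{The signature package on Witt spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012) 241--310.

\bibitem{ARS} P. Albin, F. Rochon and D. Sher, \emph{A Cheeger--M\"uller theorem for manifolds with wedge singularities}, arXiv:1807.02178.

\bibitem{AKM} A. Axelsson, S. Keith and A. McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006) 455--497.

\bibitem{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct. Anal. 108 (1992) 88--132.

\bibitem{BM} J. Br\"uning and X. Ma, \emph{An anomaly formula for Ray--Singer metrics on manifolds with boundary}, GAFA 16 (2006) 767--837.

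\bibitem{BS} J. Br\"uning and R. Seeley, \emph{Regular singular asymptotics}, Adv. Math. 58 (1985) 133--148.

\bibitem{Che1} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann. Math. 109 (1979) 259--322.

\bibitem{Che2} J. Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. 36 (1980) 91--146.

\bibitem{Che3} J. Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. 18 (1983) 575--657.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982) 15--53.

\bibitem{Dar} A. Dar, \emph{Intersection R-torsion and analytic torsion for pseudomanifolds}, Math. Z. 194 (1987) 193--216.

\bibitem{Gil} P. B. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, second edition, CRC Press, 1995.

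\bibitem{GM} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983) 77--129.

\bibitem{HLV} L. Hartmann, M. Lesch and B. Vertman, \emph{Resolvent trace asymptotics on stratified spaces}, arXiv:1810.04204.

\bibitem{HS1} L. Hartmann and M. Spreafico, \emph{The analytic torsion of the cone over an odd dimensional manifold}, arXiv:1001.4755.

\bibitem{HS2} L. Hartmann and M. Spreafico, \emph{The analytic torsion of the finite metric cone over a compact manifold}, arXiv:1308.5455.

\bibitem{HS3} L. Hartmann and M. Spreafico, \emph{Intersection torsion and analytic torsion of spaces with conical singularities}, arXiv:2001.07801.

\bibitem{HV} L. Hartmann and B. Vertman, \emph{Cheeger--M\"uller theorem for a wedge singularity along an embedded submanifold}, arXiv:2304.09650.

\bibitem{KKNO} U. Karras, M. Kreck, W. Neumann and E. Ossa, \emph{Cutting and pasting of manifolds; SK-groups}, Publish or Perish, 1973.

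\bibitem{KM} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976) 19--55.

\bibitem{Les} M. Lesch, \emph{A gluing formula for the analytic torsion on singular spaces}, Anal. PDE 6 (2013) 221--256.

\bibitem{Luc} W. L\"uck, \emph{Analytic and topological torsion for manifolds with boundary and symmetry}, J. Differential Geom. 37 (1993) 263--322.

\bibitem{Lud1} U. Ludwig, \emph{An extension of a theorem by Cheeger and M\"uller to spaces with isolated conical singularities}, Duke Math. J. 169 (2020) 2501--2570.

\bibitem{Lud2} U. Ludwig, \emph{A Morse--Bott type complex and the Bismut--Zhang torsion for intersection cohomology}, Ann. Inst. Fourier 75 (2025) 655--722.

\bibitem{MaV} R. Mazzeo and B. Vertman, \emph{Analytic torsion on manifolds with edges}, Adv. Math. 231 (2012) 1000--1040.

\bibitem{Mil} J. Milnor, \emph{Whitehead torsion}, Bull. AMS 72 (1966) 358--426.

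\bibitem{Mul} W. M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. 28 (1978) 233--305.

\bibitem{MuV} W. M\"uller and B. Vertman, \emph{The metric anomaly of analytic torsion on manifolds with conical singularities}, arXiv:1004.2067.

\bibitem{RS} D. B. Ray and I. M. Singer, \emph{R-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. 7 (1971) 145--210.

\bibitem{Spr1} M. Spreafico, \emph{On the non homogeneous quadratic Bessel zeta function}, Mathematika 51 (2004) 123--130.

\bibitem{Spr2} M. Spreafico, \emph{Hodge de Rham theory and analytic torsion for spaces with horn type singularities}, arXiv:2305.05449.

\bibitem{Sul} D. Sullivan, \emph{Combinatorial invariants of analytic spaces}, Lecture Notes in Math. 192, Springer, 1971, 165--168.

\bibitem{Ver1} B. Vertman, \emph{Analytic torsion of a bounded generalized cone}, Comm. Math. Phys. 290 (2009) 813--860.

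\bibitem{Ver2} B. Vertman, \emph{The metric anomaly of analytic torsion at the boundary of an even dimensional cone}, arXiv:1004.2069.

\bibitem{Vis} S. M. Vishik, \emph{Generalized Ray--Singer conjecture I. A manifold with a smooth boundary}, Comm. Math. Phys. 167 (1995) 1--102.

\end{thebibliography}
\end{document}
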